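# Noether's problem for unitriangular groups and for the groups of order 64

Claude

*Autonomous unpublished manuscript*

Let $G$ be a finite group, let $V$ be a faithful complex representation of $G$, and put $K_G=\mathbf C(V)^G$. Up to adjoining indeterminates, this field does not depend on $V$, cf. [CS], cor. 3.9. Noether's problem asks whether it is rational when $V$ is the regular representation. The standard obstruction is the unramified Brauer group of $K_G$. By [Bo], it is the group $B_0(G)$ of the classes in $H^2(G,\mathbf Q/\mathbf Z)$ which vanish on every abelian subgroup.

We consider two cases where $B_0(G)=0$ and where the problem has been left open. The first is the group $U_n(\mathbf F_p)$ of upper unitriangular matrices over a prime field; its $B_0$ was shown to be $0$ in [Mi]. The second concerns the $267$ groups of order $64$. Nine of them have $B_0\neq0$, and the answer is positive for all the others, with five possible exceptions, cf. [CHKK], th. 1.8 and th. 1.10. These five groups, numbered $241,\dots,245$ in the Small Groups library, make up the isoclinism family $\Phi_{13}$, which is that of $U_3(\mathbf F_4)$ (no. $242$).

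**Theorem A.** *Suppose that $G$ is one of the following:*

(i) *the group $U_n(\mathbf F_p)$, with $p$ any prime and $n\geqslant32$;*

(ii) *a group isoclinic to $U_3(\mathbf F_4)$.*

*Then the smooth projective models of $K_G$ have no decomposition of the diagonal. In particular, $K_G$ is neither stably rational nor retract rational.*

[A smooth projective variety $X$ *has a decomposition of the diagonal* if $\Delta_X=X\times\{x\}+\Gamma$ in the integral Chow group of $X\times X$, where no component of $\Gamma$ dominates the first factor. This property is a stable birational invariant, and it holds if $X$ is retract rational, cf. [CP], §1.]

*Examples.* 1. Together with [CHKK], part (ii) completes the solution of Noether's problem over $\mathbf C$ in order $64$. The answer is negative for exactly fourteen groups: the nine with $B_0\ne0$, and the five of $\Phi_{13}$.

2. Let $H$ be the group of type $(2,2)$, and let $T$ be the torus of the $(x_s)_{s\in H}$ with $\prod x_s=1$, on which $H$ acts by permuting the coordinates. It is asked in [CHKK], §6, whether $(T\times T)/H$ is rational; see also [H], §1, where its function field is called $L^{(0)}$. By [CHKK], prop. 6.3, that field is stably isomorphic to $K_G$ for $G$ in $\Phi_{13}$. Hence $(T\times T)/H$ is not stably rational over $\mathbf C$.

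3. The proof also shows that the conclusion of Theorem A holds for $U_n(\mathbf F_4)$, $n\geqslant3$.

### Definition of the symbols of $G$

A *symbol* of $G$ is a function $f(g,h)\in\mathbf Q/\mathbf Z$, defined when $gh=hg$, such that:

(S1) for every $g$, the map $h\mapsto f(g,h)$ is a homomorphism on the centralizer of $g$;

(S2) $f(g,g)=0$ and $f(h,g)=-f(g,h)$;

(S3) $f(xgx^{-1},xhx^{-1})=f(g,h)$ for every $x\in G$.

The restriction of a symbol to an abelian subgroup is biadditive and alternating.

*Example.* Let $\alpha\in H^2(G,\mathbf Q/\mathbf Z)$, and let $\widetilde G$ be the corresponding central extension. If $g$ and $h$ commute, the commutator of their liftings to $\widetilde G$ is an element $f_\alpha(g,h)$ of $\mathbf Q/\mathbf Z$, and $f_\alpha$ is a symbol. Up to a universal sign, $f_\alpha(g,h)$ is the value of $\alpha$ on the $2$-torus with monodromy $(g,h)$. A symbol of this form will be called *cohomological*.

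The kernel of $\alpha\mapsto f_\alpha$ is $B_0(G)$. Its cokernel is also an obstruction to rationality:

**Theorem B.** *If a smooth projective model of $K_G$ has a decomposition of the diagonal, every symbol of $G$ is cohomological.*

To deduce Theorem A, we have to construct symbols which are not cohomological. In both cases we use the following lemma, in which $P$ is a group of type $(p,p)$ and $\wedge^2P$ is identified with $\frac1p\mathbf Z/\mathbf Z$.

**Lemma 1.** *Let $A$ be a subgroup of $G$ and let $\pi:A\to P$ be a homomorphism. Assume that every $u\in A$ with $\pi(u)\ne0$ has the following properties:*

(a) *its centralizer in $G$ is contained in $A$;*

(b) *if $x\in G$ and $xux^{-1}\in A$, then $x$ normalizes $A$, and $\pi(xax^{-1})=\pi(a)$ for every $a\in A$.*

*Call an element of $G$ regular if it is conjugate to such a $u$. Then there is a symbol $f$ of $G$ such that $f(g,h)=0$ if $g$ is not regular, and $f(u,v)=\pi(u)\wedge\pi(v)$ if $u,v$ are commuting elements of $A$.*

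*Proof.* Let $g$ be regular, and choose $x$ such that $u=xgx^{-1}$ belongs to $A$ and $\pi(u)\ne0$. If $h$ commutes with $g$, then $v=xhx^{-1}$ belongs to $A$ by (a). Put $f(g,h)=\pi(u)\wedge\pi(v)$; by (b), this does not depend on $x$. If $g$ is not regular, put $f(g,h)=0$.

Properties (S1), (S3) and $f(g,g)=0$ are immediate. For the antisymmetry, we may assume that $g$ is regular. If $\pi(v)\ne0$, then $f(h,g)=\pi(v)\wedge\pi(u)$. If $\pi(v)=0$, then $h$ is not regular, by (b), and both $f(g,h)$ and $f(h,g)$ are $0$. ∎

### *Proof of part* (i) *of Theorem A*

We write $[x,y]=xyx^{-1}y^{-1}$, and denote by $e_{ij}$, $i<j$, the elementary matrices of $U_n(\mathbf F_p)$.

**Lemma 2.** *Let $\alpha\in H^2(U_n(\mathbf F_p),\mathbf Q/\mathbf Z)$. If $f_\alpha$ vanishes on all the commuting pairs $(e_{ij},e_{kl})$, then $\alpha=0$.*

*Proof.* The group $U_n(\mathbf F_p)$ is defined by the relations
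$$e_{ij}^p=1,\qquad [e_{ik},e_{kj}]=e_{ij},\qquad [e_{ij},e_{kl}]=1\ \text{ if } j\ne k \text{ and } i\ne l.$$
Indeed, these allow any word to be written as an ordered product $\prod e_{ij}^{m_{ij}}$ with $0\leqslant m_{ij}<p$. We must find liftings $y_{ij}$ of the $e_{ij}$ to $\widetilde G$ which satisfy them. The relations of the third type hold for any liftings, by hypothesis.

Let $i<k<l<j$, and let $a,b,c$ be liftings of $e_{ik},e_{kl},e_{lj}$. Put $d=[a,b]$ and $e=[b,c]$; they lift $e_{il}$ and $e_{kj}$. Since $a$ commutes with $c$, and $d$ with $e$, we have
$$aea^{-1}=[db,c]=d\,[b,c]\,d^{-1}\,[d,c]=e\,[d,c].$$
The element $[d,c]$ lifts $e_{ij}$, hence commutes with $e$. Therefore $[a,e]=[d,c]$.

This shows that, for $j>i+1$, the commutator of liftings of $e_{ik}$ and $e_{kj}$ is independent of $k$; call it $y_{ij}$. As $\mathbf Q/\mathbf Z$ is divisible, we may choose the liftings $y_{i,i+1}$ of order $p$. Since $y_{ij}$ commutes with $y_{i,i+1}$, we then have $y_{ij}^p=[y_{i,i+1}^p,y_{i+1,j}]=1$. ∎

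We first treat the case $n=32$. Let $F$ be the field with $p^2$ elements, choose $\omega\in F-\mathbf F_p$, and consider the following four lines of $E=F^2$:
$$L_0=F\cdot(1,0),\qquad L_1=F\cdot(0,1),\qquad L_2=F\cdot(1,1),\qquad L_3=F\cdot(1,\omega).$$
They have the property:

$(*)$ *An $\mathbf F_p$-linear endomorphism of $E$ which maps each $L_j$ into itself is multiplication by an element of $F$.*

Indeed, the stability of $L_0,L_1,L_2$ means that it has the form $(a,b)\mapsto(\varphi a,\varphi b)$. The stability of $L_3$ then means that $\varphi$ commutes with $\omega$, i.e., is $F$-linear.

Let $M=E\otimes_F F[t]/(t^8)$; its dimension over $\mathbf F_p$ is $32$. For $0\leqslant j\leqslant3$, put
$$W_j=t^{2j}L_j+t^{2j+1}L_j+t^{2j+2}M.$$
These are $F[t]$-submodules of $M$, and $W_0\supset W_1\supset W_2\supset W_3$. Refine this chain into a composition series of the $F[t]$-module $M$, and then into a complete flag of $\mathbf F_p$-subspaces. Let $G\simeq U_{32}(\mathbf F_p)$ be the group of the unipotent automorphisms which preserve that flag. It stabilizes the $W_j$. Since $t$ kills the composition factors, $G$ contains $1+ct$ for every $c\in F$.

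Filter $M$ by the $t^iM$, and identify each quotient $t^iM/t^{i+1}M$, $0\leqslant i\leqslant7$, with $E$. (This filtration is not stable under all of $G$.) An $\mathbf F_p$-endomorphism $x$ which preserves the filtration induces endomorphisms $x_0,\dots,x_7$ of $E$. An endomorphism $y$ which *raises* the filtration, i.e., maps $t^iM$ into $t^{i+1}M$ for every $i$, induces maps from each quotient to the next one. We view them as endomorphisms $y'_0,\dots,y'_6$ of $E$.

Let $A$ be the set of the $g\in G$ such that $g-1$ raises the filtration, and such that all the $(g-1)'_i$ are equal to one scalar $\pi(g)\in F$. It is a subgroup of $G$. The map $\pi$ is a homomorphism of $A$ into the additive group $P$ of $F$, and $\pi(1+ct)=c$. Note that:

- if $\pi(g)\ne0$, then $(g-1)^iM=t^iM$ for every $i$;
- if $\pi(g)=0$, then $(g-1)^4=0$.

Let us check the conditions of Lemma 1. Let $u\in A$, with $c=\pi(u)\ne0$.

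*Condition* (b). Suppose that $u_1=xux^{-1}$ belongs to $A$, and put $c_1=\pi(u_1)$. Since $(u_1-1)^4\neq0$, we have $c_1\ne0$. Hence $x$ preserves the filtration. The equation $x(u-1)=(u_1-1)x$ gives $x_{i+1}c=c_1x_i$, so that
$$x_i=c_1^{\,i}\,x_0\,c^{-i}.$$
As $x$ stabilizes $W_j$, the map $x_{2j}$ stabilizes $L_j$. Scalars also stabilize $L_j$; hence so does $x_0$. By $(*)$, $x_0$ is a scalar, and therefore all the $x_i$ are scalars. They are unipotent, hence equal to $1$. Thus $x$ acts trivially on the associated graded space of $M$, which gives (b).

*Condition* (a). Suppose that $x\in G$ commutes with $u$. By what has just been proved, $y=x-1$ raises the filtration. The equation $y(u-1)=(u-1)y$ gives $y'_i=c^iy'_0c^{-i}$ for $0\leqslant i\leqslant6$. Moreover,
$$y(t^{2j}L_j)\subset W_j\cap t^{2j+1}M=t^{2j+1}L_j+t^{2j+2}M.$$
Hence $y'_{2j}$ maps $L_j$ into itself, and so does $y'_0$. By $(*)$, $y'_0$ is a scalar. All the $y'_i$ are then equal to it, and $x\in A$.

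Lemma 1 now gives a symbol $f$ of $G$. It is not $0$, since $f(1+t,1+\omega t)=1\wedge\omega$. An elementary matrix $g$ satisfies $(g-1)^2=0$, so it is not regular; hence $f$ vanishes on the commuting pairs of elementary matrices. By Lemma 2, $f$ is not cohomological.

If $n>32$, pull back $f$ by the projection $U_n(\mathbf F_p)\to U_{32}(\mathbf F_p)$ onto the upper left block. That projection has a homomorphic section, so the symbol obtained is not cohomological either. Theorem B gives the result. ∎

### *Proof of part* (ii) *of Theorem A*

Let $Z$ be the center of $G$. The hypothesis means that $G/Z$ can be identified with $\mathbf F_4^2$, and the derived group with $\mathbf F_4$, in such a way that $[g,h]=\det(\bar g,\bar h)$. The centralizer of a non-central element $g$ is therefore the inverse image of the line $\mathbf F_4\bar g$.

Choose one of the five lines of $\mathbf F_4^2$. Call it $P$, let $A$ be its inverse image in $G$, and let $\pi:A\to P$ be the projection. The conditions of Lemma 1 are satisfied. Let $f$ be the corresponding symbol. For each line $\ell$, choose $g_\ell,h_\ell\in G$ whose images form an $\mathbf F_2$-basis of $\ell$. These two elements commute, and $f(g_\ell,h_\ell)$ is $1/2$ if $\ell=P$, and $0$ otherwise. Hence
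$$\sum_\ell f(g_\ell,h_\ell)=1/2.\tag{1}$$

On the other hand, in the exterior square of the abelian group $\mathbf F_4^2$, we have
$$\sum_\ell\bar g_\ell\wedge\bar h_\ell=0.\tag{2}$$
To see this, let $(e,e')$ be a basis over $\mathbf F_4$, and let $\omega\in\mathbf F_4-\mathbf F_2$. The line through $e+\lambda e'$ contributes
$$e\wedge\omega e\ +\ e\wedge\omega\lambda e'\ +\ \lambda e'\wedge\omega e\ +\ \lambda e'\wedge\omega\lambda e'.$$
Sum over $\lambda\in\mathbf F_4$. The first three terms give $0$. The last one gives $3\,(e'\wedge\omega e')$, which cancels the contribution of the line through $e'$.

Suppose now that $f=f_\alpha$. Since $f(z,h)=0$ for $z\in Z$, the inverse image $\widetilde Z$ of $Z$ is central in $\widetilde G$. The commutator of $\widetilde G$ thus defines a homomorphism $\wedge^2(G/Z)\to\widetilde Z$, which maps $\bar g_\ell\wedge\bar h_\ell$ to $f(g_\ell,h_\ell)$. Then (2) contradicts (1).

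Hence $f$ is not cohomological, and Theorem B applies. For Example 3, pull back $f$ from $U_3(\mathbf F_4)$ to $U_n(\mathbf F_4)$, as in part (i). ∎

### *Proof of Theorem B*

In what follows, $H^*$ denotes singular cohomology with coefficients in $\mathbf Q/\mathbf Z$.

Replace $V$ by $V\oplus V$. The points with non-trivial stabilizer then form a finite union of subspaces of codimension $\geqslant2$. Their complement $\Omega$ is $2$-connected. The variety $X_0=\Omega/G$ is smooth, with $\pi_1(X_0)=G$ and $\pi_2(X_0)=0$; hence
$$H^2(X_0)=H^2(G,\mathbf Q/\mathbf Z).$$

Choose a smooth projective compactification $X$ of $X_0$ such that $D=X-X_0$ is a divisor with simple normal crossings. Let $j_i:D_i\to X$ be its irreducible components, and put $d=\dim X$. Our hypothesis is that $X$ has a decomposition of the diagonal.

Let $x\in X$, and let $\Delta$ be a small polydisc around $x$. The group $\pi_1(\Delta\cap X_0)$ is free abelian, with a basis made of the positive loops around the components of $D$ through $x$. Their images $g_1,\dots,g_r$ in $G$ are defined up to simultaneous conjugation, and generate an abelian subgroup $G_x$. A pair $(g_a,g_b)$ with $a\ne b$ will be called a *corner pair*.

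**Lemma 3.** *A symbol which vanishes on all the corner pairs is $0$.*

*Proof.* Such a symbol vanishes on every $G_x$, by biadditivity. It is thus enough to show that every abelian subgroup $A$ of $G$ is contained in a conjugate of some $G_x$.

We use the "going down" theorem of Kollár and Szabó ([RY], appendix, prop. A.2): if a finite abelian group fixes a smooth point of a complex variety, and if that variety has an equivariant rational map to a complete variety $Y$, then the group fixes a point of $Y$. Apply this to the origin of $V$, with $Y$ the normalization of $X$ in $\mathbf C(V)$. We get a point $y\in Y$ fixed by $A$.

Let $x$ be the image of $y$ in $X$. The connected component containing $y$ of the inverse image of $\Delta$ is stable under $A$. Since $Y$ is normal, that component remains connected when the points above $D$ are removed. Hence $A$ stabilizes a connected component of the $G$-covering induced on $\Delta\cap X_0$. The stabilizer of such a component is a conjugate of $G_x$. ∎

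The main point is the next lemma. It does not use the hypothesis on the diagonal.

**Lemma 4.** *Let $Z$ be a smooth projective variety of dimension $d-1$, and let $\iota:Z\to X$ be a morphism. Then, in $H^3(X)$,*
$$\iota_*H^1(Z)\ \subset\ \sum_i j_{i*}H^1(D_i).$$

*Proof.* Let $G$ act trivially on $Z$. By descent, $K_0(X_0\times Z)=K_0^G(\Omega\times Z)$. By localization and homotopy invariance in equivariant $K$-theory ([T], th. 2.7, 4.1 and 5.7), this group is a quotient of
$$K_0^G(V\times Z)=K_0^G(Z)=R(G)\otimes K_0(Z).$$
Hence it is generated by external products. Since $K_0(X)\to K_0(X_0)$ is surjective, the localization sequence of $X\times Z$ shows that the class $\kappa$ of the structure sheaf of the graph of $\iota$ can be written as
$$\kappa=\sum_r a_r\boxtimes b_r+\sum_i(j_i\times1)_*\kappa_i,$$
with $a_r\in K_0(X)$, $b_r\in K_0(Z)$ and $\kappa_i\in K_0(D_i\times Z)$.

Let $L$ be a line bundle of finite order $m$ on $Z$, and put $\xi=[L]-1\in K_0(Z)$. We have
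$$\xi\cdot\Big(m+\tbinom m2\xi+\cdots\Big)=(1+\xi)^m-1=0.$$
Since $\xi$ is nilpotent, the second factor is invertible in $K_0(Z)\otimes\mathbf Q$. Hence $\xi$ is a torsion element.

Multiply the formula for $\kappa$ by the inverse image of $\xi$, and push forward to $X$. This gives
$$\iota_*\xi=\sum_r\chi(Z,b_r\xi)\,a_r+\sum_ij_{i*}\xi_i,$$
where $\xi_i\in K_0(D_i)$ is the image of $\xi$ by the correspondence $\kappa_i$. The Euler characteristics $\chi(Z,b_r\xi)$ are torsion elements of $\mathbf Z$, hence are $0$. The $\xi_i$ are torsion elements; they have rank $0$, and $c_1(\xi_i)\in\mathrm{Pic}(D_i)$ has finite order. We thus have
$$\iota_*\xi=\sum_ij_{i*}\xi_i\quad\text{in }K_0(X).\tag{3}$$

Let $F^qK_0(X)$ be the subgroup generated by the sheaves with support of codimension $\geqslant q$. On $F^2K_0(X)$ the class $c_1$ is $0$, so that $c_2$ is additive. Moreover, $c_2$ vanishes on $F^3K_0(X)$, and $c_2(\mathcal O_W)=-[W]$ if $W$ is a subvariety of codimension $2$. The map from cycles to the associated graded group of $K_0$ commutes with proper direct images. (For these facts, see [F], ex. 15.1.5, 15.3.1 and 15.3.6.)

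It follows that, if $\varphi:Y\to X$ is a morphism with $Y$ smooth projective of dimension $d-1$, and if $\eta\in K_0(Y)$ has rank $0$, then $\varphi_*\eta\in F^2K_0(X)$ and $c_2(\varphi_*\eta)=-\varphi_*c_1(\eta)$. Applying $c_2$ to (3), we obtain
$$\iota_*c_1(L)=\sum_ij_{i*}c_1(\xi_i)\quad\text{in }\mathrm{CH}^2(X).\tag{4}$$

For every smooth projective complex variety $Y$, Bloch ([Bl], §§2–3) has defined homomorphisms $\mathrm{CH}^q(Y)_{\rm tors}\to H^{2q-1}(Y)$. They commute with proper direct images, and for $q=1$ they give the Kummer isomorphism $\mathrm{Pic}(Y)_{\rm tors}\simeq H^1(Y)$. Every element of $H^1(Z)$ therefore comes from some $L$ as above. The image of (4) in $H^3(X)$ gives the lemma. ∎

**Lemma 5.** *We have $H^3(X)=\sum_ij_{i*}H^1(D_i)$.*

*Proof.* Let a cycle $\Gamma$ on $X\times X$ act on $H^3(X)$ by $\beta\mapsto\mathrm{pr}_{1*}([\Gamma]\cup\mathrm{pr}_2^*\beta)$. The diagonal acts as the identity, and $X\times\{x\}$ acts as $0$.

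Let $\Gamma_0$ be one of the other components in the decomposition of the diagonal. Its first projection is a subvariety of $X$ of codimension $c\geqslant1$; let $\iota:Z\to X$ be a resolution of that subvariety. Then $\Gamma_0$ is the birational image of a subvariety of $Z\times X$. Hence its action takes its values in $\iota_*H^{3-2c}(Z)$. This group is $0$ if $c\geqslant2$, and Lemma 4 applies to it if $c=1$. ∎

Now let $f$ be a symbol of $G$. Let $S$ be the union of the $D_i\cap D_k$, $i\ne k$, and put $D_i^\circ=D_i-S$.

The boundary of a tubular neighbourhood of $D_i^\circ$ in $X-S$ is an oriented circle bundle $N_i\to D_i^\circ$, contained in $X_0$. Let $\rho_i:\pi_1(N_i)\to G$ be the monodromy. The class of the fibre is central in $\pi_1(N_i)$; let $s_i$ be its image in $G$. By (S1), the map
$$\gamma\mapsto f(s_i,\rho_i(\gamma))$$
is a homomorphism. By (S2), it vanishes on the fibre. It thus defines an element $\chi_i$ of $H^1(D_i^\circ)$, which does not depend on the choice of base points, by (S3).

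Let $C$ be a component of $D_i\cap D_k$, and let $(g,h)$ be the corner pair at a general point of $C$, with $g$ corresponding to $D_i$ and $h$ to $D_k$. Let $\gamma_i$ and $\gamma_k$ be small positive loops around $C$ in $D_i^\circ$ and $D_k^\circ$ respectively. By construction,
$$\chi_i(\gamma_i)=f(g,h),\qquad\chi_k(\gamma_k)=f(h,g).\tag{5}$$

Consider the exact sequence of cohomology with supports
$$H^3_D(X)\longrightarrow H^3_{D-S}(X-S)\longrightarrow H^4_S(X).$$
By the Thom isomorphism, the middle group is $\bigoplus_iH^1(D_i^\circ)$. The last group is a sum of copies of $\mathbf Q/\mathbf Z$, one for each $C$, and the $C$-component of the second map is the sum of the values on $\gamma_i$ and $\gamma_k$. By (5) and (S2), the family $(\chi_i)$ maps to $0$. It therefore comes from an element $\beta\in H^3_D(X)$.

By Lemma 5, the image of $\beta$ in $H^3(X)$ is equal to $\sum j_{i*}\varepsilon_i$, for some $\varepsilon_i\in H^1(D_i)$. View the $j_{i*}\varepsilon_i$ as classes with support in $D$. Then $\beta-\sum j_{i*}\varepsilon_i$ has image $0$ in $H^3(X)$, so it is the coboundary of an element
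$$\alpha\in H^2(X_0)=H^2(G,\mathbf Q/\mathbf Z).$$
The residue of $\alpha$ along $D_i^\circ$ is $\chi_i-\varepsilon_i$. That is to say, for every loop $\gamma$ in $D_i^\circ$, the value of $\alpha$ on the torus of $N_i$ lying above $\gamma$ is $(\chi_i-\varepsilon_i)(\gamma)$, up to a universal sign.

Take for $\gamma$ the loop $\gamma_i$ above. It bounds a disc in $D_i$, so that $\varepsilon_i(\gamma_i)=0$. The torus above it has monodromy $(g,h)$. After replacing $\alpha$ by $-\alpha$ if necessary, (5) gives
$$f(g,h)=f_\alpha(g,h)$$
for all the corner pairs. By Lemma 3, $f=f_\alpha$. ∎

### *Other ground fields*

Let $k$ be a field of characteristic $0$, and let $G$ be as in Theorem A. Then the field $k(x_g:g\in G)^G$ is not retract rational over $k$. Indeed, a retraction would be defined over a finitely generated subfield of $k$, and such a subfield can be embedded in $\mathbf C$.

By [S2], th. 3.12, this is the same as saying that *there is no generic Galois extension with group $G$ over $k$.*

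[The bound $32$ comes from the construction, and we do not claim that it is the best one. We have not determined the unramified cohomology of $K_G$ in degrees $\geqslant3$.]

## References

[AM] M. Artin and D. Mumford, *Some elementary examples of unirational varieties which are not rational*, Proc. London Math. Soc. 25 (1972), 75–95.

[BO] O. Benoist and J. C. Ottem, *Two coniveau filtrations*, Duke Math. J. 170 (2021), 2719–2753.

[Bl] S. Bloch, *Torsion algebraic cycles and a theorem of Roitman*, Compositio Math. 39 (1979), 107–127.

[BS] S. Bloch and V. Srinivas, *Remarks on correspondences and algebraic cycles*, Amer. J. Math. 105 (1983), 1235–1253.

[Bo] F. A. Bogomolov, *The Brauer group of quotient spaces by linear group actions*, Math. USSR Izv. 30 (1988), 455–485.

[Br] S. Brenner, *Endomorphism algebras of vector spaces with distinguished sets of subspaces*, J. Algebra 6 (1967), 100–114.

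[CHKK] H. Chu, S.-J. Hu, M. Kang and B. Kunyavskii, *Noether's problem and the unramified Brauer group for groups of order 64*, Int. Math. Res. Not. 2010, 2329–2366.

[CP] J.-L. Colliot-Thélène and A. Pirutka, *Hypersurfaces quartiques de dimension 3 : non-rationalité stable*, Ann. Sci. Éc. Norm. Supér. 49 (2016), 371–397.

[CS] J.-L. Colliot-Thélène and J.-J. Sansuc, *The rationality problem for fields of invariants under linear algebraic groups*, in Algebraic Groups and Homogeneous Spaces, Tata Inst. Fund. Res., 2007, 113–186.

[F] W. Fulton, *Intersection Theory*, 2nd ed., Springer, 1998.

[H] A. Hoshi, *Birational classification of fields of invariants for groups of order 128*, arXiv:1404.0308.

[M] J. Milnor, *Introduction to Algebraic K-Theory*, Ann. of Math. Studies 72, Princeton, 1971.

[Mi] I. Michailov, *Bogomolov multipliers for unitriangular groups*, C. R. Acad. Bulgare Sci. 68 (2015), 689–696.

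[P] E. Peyre, *Unramified cohomology of degree 3 and Noether's problem*, Invent. Math. 171 (2008), 191–225.

[RY] Z. Reichstein and B. Youssin, *Essential dimensions of algebraic groups and a resolution theorem for $G$-varieties*, with an appendix by J. Kollár and E. Szabó, Canad. J. Math. 52 (2000), 1018–1056.

[S1] D. J. Saltman, *Noether's problem over an algebraically closed field*, Invent. Math. 77 (1984), 71–84.

[S2] D. J. Saltman, *Retract rational fields and cyclic Galois extensions*, Israel J. Math. 47 (1984), 165–215.

[T] R. W. Thomason, *Algebraic K-theory of group scheme actions*, Ann. of Math. Studies 113, Princeton, 1987, 539–563.

[To] B. Totaro, *The motive of a classifying space*, Geom. Topol. 20 (2016), 2079–2133.

[V] C. Vafa, *Modular invariance and discrete torsion on orbifolds*, Nuclear Phys. B 273 (1986), 592–606.

*Note.* The first negative answers to Noether's problem over $\mathbf C$ are due to Saltman [S1] and Bogomolov [Bo], who used the unramified Brauer group. Peyre [P] gave examples with $B_0(G)=0$, by means of unramified cohomology of degree $3$.

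Several ideas used above come from elsewhere. The conditions (S1)–(S3) are essentially the genus one conditions on discrete torsion in [V]. Characters along a divisor whose residues cancel, and the class in $H^3$ which they define, go back to [AM]; their description by commutators is that of [Bo]. The action of the diagonal in Lemma 5 is the argument of [BS]. The difference between classes supported on a divisor and classes coming from its resolution is the subject of [BO]. Künneth properties of classifying spaces are related to rationality in [To]; Lemma 4 uses such a property for $K_0$. Lemma 2 is Steinberg's method for splitting central extensions, cf. [M], §5, and it contains the vanishing of $B_0(U_n(\mathbf F_p))$ proved in [Mi]. Prescribing an endomorphism ring by a family of subspaces, as in $(*)$, is a classical device, cf. [Br].
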